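\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{standing}{Standing hypotheses}
\newtheorem*{pinching}{Pinching hypothesis}
\numberwithin{equation}{section}

\def\s{{\rm s}}
\def\cu{{\rm cu}}
\def\uu{{\rm uu}}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cY{\mathcal Y}
\def\htan{h_{\rm tan}}
\def\eps{\varepsilon}

\begin{document}

\title[Hyperbolic blenders]{Hyperbolic blenders:\\ transversality and continuous densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a hyperbolic set of an individual map to be a blender, with no perturbation. It applies to pinched basic sets in dimension three, including invariant graphs over horseshoes, and to saddle sets of surface endomorphisms. The set is a blender as soon as its central pressure exceeds its entropy of tangencies. In the absence of tangencies this reaches the sharp threshold of dimension one. The main step shows that all projections of a suitable measure have H\"older densities. We deduce the exact range of blenders in a H\'enon-like family, and the continuity of the SRB density of every transversal fat solenoidal attractor.
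\end{abstract}

\maketitle

\section{Introduction}

We study when a given hyperbolic set is a \emph{blender}, that is, when its stable or unstable set robustly behaves as if it had one more dimension.

This question underlies the work of D\'iaz, Gelfert, Gr\"oger, and J\"ager \cite{DGGJ} on invariant graphs of three-dimensional skew products. They express the box dimension of unstable slices as the zero $d$ of a pressure function. When unstable slices of the base are connected, their proof uses the intermediate value theorem. Over a Cantor set they must assume instead that the graph is a blender of a particular type, and they verify this for examples with explicit overlaps.

A blender requires $d\ge1$, and one would like to know whether $d>1$ suffices. It does not always: a graph can be flat, with its stable set inside a plane. We show that it does under a transversality condition which can be checked on a given system.

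\subsection{Previous results on the existence of blenders}

Blenders were introduced by Bonatti and D\'iaz \cite{BD}. For a specific map they are detected by an explicit covering argument, done by hand \cite{BDV,DP} or by computer \cite{CKOZ,HMT}.

Other results produce blenders by perturbation. Moreira and Silva \cite{MS}, following Moreira and Yoccoz \cite{MY}, showed that horseshoes of upper stable dimension greater than one can be perturbed into blenders. Avila, Crovisier, and Wilkinson \cite{ACW} treated larger centres for affine horseshoes of nearly maximal entropy. For endomorphisms, Berger conjectured that large entropy yields a blender outside a set of infinite codimension. Biebler \cite{Bie} proved that in the plane prevalent perturbations have unstable sets of positive area. None of these results says which maps have the property.

For individual nonlinear systems, the known results concern dimension and measure. Tsujii \cite{Tsu} proved that a transversality condition gives fat solenoidal attractors an $L^2$ density. Li, Pan, Tong, and Xu \cite{LPTX} computed dimensions of nonconformal planar repellers; see also Wu's projection theorem \cite{Wu}, and \cite{BKK,ARW} for projections of self-affine and self-similar measures. Neither full dimension nor an $L^2$ density produces an open set. For that one has to control \emph{every} leaf, and not only almost every leaf.

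\subsection{Setting}

A \emph{basic set} $\Lambda$ is a compact, transitive, hyperbolic set which is maximal invariant in a small neighbourhood $U$. We write $P$ for the topological pressure on $\Lambda$.

\begin{standing}
The map $f$ is a $C^3$ diffeomorphism of a three-manifold. The basic set $\Lambda$ has a dominated splitting $E^\s\oplus E^\cu\oplus E^\uu$ into line bundles, with $E^\s$ contracted and $E^\cu\oplus E^\uu$ expanded.
\end{standing}

\begin{pinching}
For some $n$ and at all points of $\Lambda$,
\[
\|Df^n|_{E^\s}\|\,\|Df^n|_{E^\uu}\|<\|Df^n|_{E^\cu}\|.
\]
\end{pinching}

We call $\Lambda$ a \emph{blender} if there is a nonempty $C^1$-open set of arcs in $U$, transverse to (an extension of) $E^\s\oplus E^\cu$, each of which meets $\bigcap_{n\ge0}g^{-n}(U)$ for all $g$ in a fixed $C^1$-neighbourhood of $f$.

Put $\varphi^\cu=-\log\|Df|_{E^\cu}\|$. For the graphs in \cite{DGGJ}, the inequality $P(\varphi^\cu)>0$ is equivalent to $d>1$, and the strict form of their pinching condition implies ours.

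\subsection{Basic sets in dimension three}

Two points $p,p'\in\Lambda$ on the same stable manifold are \emph{tangent} if the angle between the planes $E^\s\oplus E^\uu$ at $f^n(p)$ and at $f^n(p')$ is $O(\operatorname{dist}(f^n(p),f^n(p')))$ as $n\to\infty$. This is the case when the stable holonomy carries $E^\uu_p$ to $E^\uu_{p'}$.

Let $t_n(r)$ be the largest cardinality of a set of mutually tangent points in one local stable manifold which is $(n,r)$-separated for $f^{-1}$. The \emph{entropy of tangencies} is
\[
\htan=\lim_{r\to0}\limsup_{n\to\infty}\frac1n\log t_n(r).
\]

\begin{maintheorem}\label{tA}
Assume the Standing and Pinching hypotheses. If $P(\varphi^\cu)>\htan$, then $\Lambda$ is a blender.
\end{maintheorem}

\begin{remark}[Sharpness]\label{r.sharp}
If $P(\varphi^\cu)<0$, then $\Lambda$ is not a blender, by a standard covering argument. Thicken an arc to a surface transverse to $E^\s$ and foliated by nearby arcs. Its intersection with the local stable set is covered by sets of diameter $e^{S_n\varphi^\cu(p)+\eps n}$, with $p$ in a separated subset of $\Lambda$. So it has zero length, and almost every arc misses it. Thus, for graphs without tangencies, $d=1$ is the exact threshold.
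\end{remark}

The following family of skew products is the usual test case for blenders.

\begin{maincorollary}\label{cHenon}
Let $\mu\le-9$, $0<|\beta|\le1/20$, and $1<\xi<4$. The set of bounded orbits of
\[
(x,y,z)\mapsto(y,\ \mu+y^2+\beta x,\ \xi z+y)
\]
is a blender if and only if $\xi<2$.
\end{maincorollary}

D\'iaz and P\'erez \cite{DP} obtained blenders for $\xi\in(1.18,1.19)$, $\mu\in(-10,-9)$, and small $\beta$. The family is studied numerically in \cite{HKOS}, and with computer-assisted proofs in \cite{CKOZ}.

\subsection{Saddle sets of surface endomorphisms}

Let now $\Lambda$ be a basic set of saddle type of a local diffeomorphism $f$ of a surface. It is a \emph{blender} if there is a nonempty open set all of whose points have a backward $g$-orbit in $U$, for all $g$ in a fixed $C^1$-neighbourhood of $f$. Put $\varphi^\s=\log\|Df|_{E^\s}\|$.

Here the unstable direction depends on the past. For $p\in\Lambda$ and a line $E\subset T_pM$, count the points which occur at time $-n$ in a past of $p$ in $\Lambda$ with unstable direction $E$. Let $t_n$ be the maximum of this number over $p$ and $E$. The sequence $t_n$ is submultiplicative, and we put $\htan=\lim\frac1n\log t_n$.

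\begin{maintheorem}\label{tB}
Let $\Lambda$ be a basic set of saddle type of a $C^{1+\alpha}$ local diffeomorphism of a surface. If $P(\varphi^\s)>\htan$, then $\Lambda$ is a blender.
\end{maintheorem}

\begin{maincorollary}\label{cSol}
Let $T(x,y)=(bx,\lambda y+\psi(x))$ act on $\bR/\bZ\times\bR$, where $b\ge2$ is an integer, $1/b<\lambda<1$, and $\psi$ is $C^2$. If $t_n<(b\lambda)^n$ for some $n$, then the SRB measure of $T$ has a H\"older continuous density. In particular, the attractor has nonempty interior.
\end{maincorollary}

This hypothesis follows from Tsujii's transversality condition, which holds for an open and dense set of $\psi$ whenever $b\lambda>1$ \cite{Tsu}. Avila, Gou\"ezel, and Tsujii \cite{AGT} obtained generic densities of Sobolev class $W^s$ when $b\lambda^{1+2s}>1$. That gives continuity only under a stronger expansion of area.

\begin{remark}[What is not proved]
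The inequalities in Theorems~\ref{tA} and~\ref{tB} are sufficient but not necessary: in the affine blenders of \cite{BDV} all unstable leaves are tangent. We do not know whether one pair of nontangent points, together with $d>1$, suffices in Theorem~\ref{tA}. Our argument sees tangencies only to first order. For this reason the hypothesis of Theorem~\ref{tA} should be expected only when the strong unstable rate exceeds the square of the central one.
\end{remark}

\subsection{Main ingredients and organization}

In Section~\ref{sFam} we isolate the structure common to both settings and state Theorem~\ref{tD} on densities. Section~\ref{sEx} treats the two examples.

To prove Theorem~\ref{tD} we bound an exponential sum over the cylinders which meet one given thin tube. We use the majorants of Dolgopyat \cite{Dol}, with cancellation coming from a mixed difference between past and future as in Dyatlov--Jin \cite{DJ}. Two further steps are needed because the tube is sparse and arbitrary. In Section~\ref{sRound} we round the dynamics, so that different pasts have exactly the same set of futures in the tube. In Section~\ref{sCancel} we show that a word which escapes cancellation can be reconstructed backwards from its end, so that there are few such words.

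Section~\ref{sDens} deduces the continuity of the densities. In Section~\ref{sProof} their superlevel sets serve as recurrent sets in the sense of \cite{MY,MS}, which proves Theorems~\ref{tA} and~\ref{tB}.

\section{Preliminaries on families of projections}\label{sFam}

Let $\cA$ be a finite alphabet and $\Sigma=\cA^{\mathbb N}$. Let $\nu$ be a Bernoulli measure with positive weights $p_a$. For a word $u$, let $|u|$ be its length and $p_u$ the measure of its cylinder.

A \emph{family of projections} is a set $\cY$ whose elements $Y$ define uniformly bounded continuous functions $Y\colon\Sigma\to\bR$. For each $a\in\cA$ we are given $Y^a\in\cY$ and $\lambda(Y,a)>0$ such that
\[
Y(aw)-\lambda(Y,a)Y^a(w)\quad\text{does not depend on }w.
\]
Put $Y^{ua}=(Y^u)^a$ and $\lambda(Y,ua)=\lambda(Y,u)\lambda(Y^u,a)$. For $t\in\bR$ define $t_u$ by
\[
Y(uw)-t=\lambda(Y,u)(Y^u(w)-t_u).
\]

We assume that there are positive numbers $r_u,G_u$, functions $\Theta_v\colon\cY\to\bR$ and $X_Y\colon\Sigma\to\bR$, and constants $C>1$ and $\vartheta,\alpha\in(0,1)$ with the following properties. Here $Y,Z\in\cY$ and the words $u,v$ are arbitrary, and $\asymp$ means equality up to a factor $C$.

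\begin{itemize}
\item[(P1)] (distortion) We have $r_{uv}\asymp r_ur_v$, $G_{uv}\asymp G_uG_v$, and $\lambda(Y,u)\asymp r_u$. Both $r_u$ and $G_u$ lie between $C^{-1}e^{-C|u|}$ and $C\vartheta^{|u|}$. Moreover
\[
|\log\lambda(Y^v,a)-\log\lambda(Z^v,a)|\le C\vartheta^{|v|}.
\]
\item[(P2)] (mixed differences) Let $w,w'\in\Sigma$. Put $D=Y^v-Z^v$, $X=X_{Y^v}$, and $\delta=|Y^v(w)-Y^v(w')|$. Then
\begin{align*}
|D(w)-D(w')|&\le CG_v+C\vartheta^{|v|}\delta,\\
|D(w)-D(w')|&\ge C^{-1}G_v\,|\Theta_v(Y)-\Theta_v(Z)|\,|X(w)-X(w')|\\
&\qquad-CG_v(\vartheta^{|v|}+\delta^\alpha)-C\vartheta^{|v|}\delta .
\end{align*}
\item[(P3)] (tangencies) There is $h_0\ge0$ such that for every $n$ there is $\eps>0$ for which the following holds for all $Y$ and all $i\le n$.
\begin{itemize}
\item[(a)] Let $|v|\ge1/\eps$. The words $u$ with $|u|\ge1/\eps$ for which $\Theta_v(Y^u)$ lies in a given interval of length $2\eps$ have at most $Ce^{h_0i}$ distinct endings of length $i$.
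\item[(b)] Let $|u|\ge1/\eps$. The sequences $w$ for which $(Y^u(w),X_{Y^u}(w))$ lies in a given square of side $2\eps$ have at most $Ce^{h_0i}$ distinct beginnings of length $i$.
\end{itemize}
\item[(P4)] (excess entropy) There is $h_1>h_0$ with $p_u\le Ce^{-h_1|u|}r_u$.
\end{itemize}

\begin{theorem}\label{tD}
Under {\rm(P1)--(P4)} there is $\gamma>0$ such that every measure $Y_*\nu$, $Y\in\cY$, has a density $\rho_Y$, and $\sup_Y\|\rho_Y\|_{C^\gamma}<\infty$.
\end{theorem}

We note a consequence. Testing against a mollifier of width $\delta$ gives
\begin{equation}\label{e.cont}
\|\rho_Y-\rho_Z\|_\infty\le C\delta^\gamma+C\delta^{-2}\|Y-Z\|_\infty .
\end{equation}
So $\rho_Y$ depends H\"older continuously on the function $Y$.

\section{Examples}\label{sEx}

\subsection{Fat solenoidal attractors}

\begin{proof}[Proof of Corollary~\ref{cSol}]
Let $\cA=\{0,\dots,b-1\}$ with equal weights. For $x\in[0,1]$ put $x_0=x$, $x_n=(x_{n-1}+w_n)/b$, and
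\[
Y_x(w)=\sum_{n\ge1}\lambda^{n-1}\psi(x_n).
\]
The SRB measure is $\int\delta_x\times(Y_x)_*\nu\,dx$. We take $Y_x^a=Y_{(x+a)/b}$, $r_u=\lambda^{|u|}$, $G_v=b^{-|v|}$, $\Theta_v(Y_x)=x$, and $X_{Y_x}=\partial_xY_x$.

Property (P1) is clear, and (P4) holds with $h_1=\log(b\lambda)$. Taylor's formula gives
\[
Y_x^v-Y_{x'}^v=G_v(x-x')X_{Y_x^v}+O(G_v^2),
\]
hence (P2). In (P3a) there are at most two endings, since the ending of $u$ gives the leading digits of $\Theta_v(Y^u)$. In (P3b) there are at most $t_i$ beginnings if $\eps$ is small, by compactness. So any $h_0\in(\htan,h_1)$ works. Theorem~\ref{tD} and \eqref{e.cont} finish the proof.
\end{proof}

\subsection{A H\'enon-like family}

\begin{proof}[Proof of Corollary~\ref{cHenon}]
The base map is a horseshoe \cite{DN}. Its bounded orbits solve $y_{n+1}=\mu+y_n^2+\beta y_{n-1}$ and are coded by the signs of the $y_n$. The set $\Lambda$ is the graph $z_0=-\sum_{n\ge0}\xi^{-n-1}y_n$.

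Let $\bar\rho$ be the positive root of $\bar\rho^2=(1+|\beta|)\bar\rho-\mu$, and let $\rho^2=\bar\rho^2-2(1+|\beta|)\bar\rho$. Then $\rho\le|y_n|\le\bar\rho$. Since $\bar\rho\ge3.54$ and $\bar\rho\ge3.4(1+|\beta|)$, we have
\[
\rho\ge2.27,\qquad\bar\rho\le1.56\rho .
\]
An orbit of strong unstable vectors has the form $(\eta_{n-1},\eta_n,\zeta_n)$, where
\[
\eta_{n+1}=2y_n\eta_n+\beta\eta_{n-1},\qquad\zeta_n=\sum_{k<n}\xi^{n-k-1}\eta_k .
\]
The ratio $\kappa_n=\eta_{n+1}/\eta_n=2y_n+\beta/\kappa_{n-1}$ has the sign of $y_n$, and
\[
4.5\le1.99\rho\le|\kappa_n|\le3.13\rho .
\]
So the Standing hypotheses hold. Pinching holds because the base has Jacobian $|\beta|<\xi$. Finally $P(\varphi^\cu)=\log(2/\xi)$. By Remark~\ref{r.sharp}, $\Lambda$ is not a blender for $\xi>2$, and by robustness it is not one for $\xi=2$.

Let $\xi<2$. By Theorem~\ref{tA} it suffices to show that no two distinct points are tangent. Suppose that two are, and mark the second by primes. After a shift of time, $y_ny_n'>0$ for $n\ge0$ and $y_{-1}y'_{-1}<0$.

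Put $\delta_n=y_n-y_n'$ and $\theta=|\beta|/(1.55\rho)$. From $\delta_{n+1}=(y_n+y_n')\delta_n+\beta\delta_{n-1}$ and $2\rho-1\ge1.55\rho$ we get $|\delta_n|\le3.12\rho\,\theta^{n+1}$ for $n\ge0$. Hence $\kappa_n-\kappa_n'=O(\theta^n)$, and we can normalize so that $\eta_0'=1$ and $\eta_n/\eta_n'=1+O(\theta^n)$. Then
\[
|\delta_n\eta_n'|\le0.101^{n+1},\qquad e_n:=\eta_n-\eta_n'=O(0.101^n).
\]
The planes $E^\s\oplus E^\uu$ are graphs over the base with bounded slopes. By tangency they are $O(\theta^n)$-close at time $n$. So $\zeta_n-\zeta_n'\to0$, which gives
\begin{equation}\label{e.tangent}
\sum_{k\in\bZ}\xi^{-k}e_k=0 .
\end{equation}

Let $E=\sum_{k\ge0}\xi^{-k}|e_k|$. Summing the relation $2y_ne_n=e_{n+1}-\beta e_{n-1}-2\delta_n\eta_n'$ gives
\[
2\rho E\le(\xi+|\beta|)E+|\beta||e_{-1}|+0.226,\qquad|e_{-1}|\le(2+E)/4.5 .
\]
Thus $(2\rho-2.07)E\le0.249$. It follows that $E\le0.23/\rho$ and $\eta_0\ge0.89$. On the other hand,
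\[
\sum_{k<0}\xi^{-k}\eta_k=\frac{\eta_0}{\kappa_{-1}}\,\xi\Big(1+\frac{\xi}{\kappa_{-2}}+\cdots\Big),
\qquad
\xi\Big(1-\frac{\xi}{4.5-\xi}\Big)\ge0.4 .
\]
The primed sum has the opposite sign. Therefore
\[
\Big|\sum_{k<0}\xi^{-k}e_k\Big|\ge\frac{1.89\cdot0.4}{3.13\rho}>\frac{0.24}{\rho}>E,
\]
which contradicts \eqref{e.tangent}.
\end{proof}

\section{Rounding the dynamics along a tube}\label{sRound}

In Sections~\ref{sRound}--\ref{sDens} we assume (P1)--(P4). Put
\[
m(\delta)=\sup_{Y,t}\nu\{|Y-t|\le\delta\},\qquad 1-s=\liminf_{\delta\to0}\frac{\log m(\delta)}{\log\delta}.
\]
Then $0\le s\le1$. We will see at the end that $s=0$. The aim of this section and the next is the following estimate.

\begin{proposition}\label{pMain}
There are $\eta_3,c_0>0$ such that for all large $R$ and all $Y\in\cY$, $t\in\bR$, there is a measurable set $E\supset\{|Y-t|\le R^{\eta_3-1}\}$ with
\[
\Big|\int_Ee^{i\omega RY}\,d\nu\Big|\le R^{s-1-c_0}\qquad\text{for }\tfrac12\le|\omega|\le2 .
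\]
\end{proposition}

We use the following parameters, chosen in this order: a small $q>0$, a large integer $L$, small $\eta_1>\eta_2>0$, a large integer $n_*$, a small $c>0$, and a small $\eta_3>0$. Constants $C$ depend only on the family. Constants $C_L$ and $O(\cdot)$ may also depend on $L$. The symbol $o(1)$ refers to $R\to\infty$, uniformly in $Y,t,\omega$.

A \emph{block} is a word of length $L$. Until the end of Section~\ref{sCancel}, all words and endings consist of whole blocks, and $a$ denotes a block. We take $L$ so large that $G_{av},G_{va}\le G_v/4$ and $\lambda(\cdot,a)\le1/8$.

\subsection{Labels}

Fix $Y,t,R$. Put $W=R^{\eta_3}$, $\zeta=R^{-\eta_2}$, and
\[
F_u(w)=R(Y(uw)-t)=\frac{Y^u(w)-t_u}{\ell_u},\qquad\ell_u=\frac1{R\lambda(Y,u)} .
\]
We may assume that $|F_\emptyset|\le W$ somewhere, since otherwise $E=\emptyset$ works. Let $K$ be ten times the constant in (P2).

A \emph{label} is a tuple $\sigma=(n,v,\ell,y)$, to which we attach the function $F_\sigma=(Y^v-y)/\ell$. It is \emph{final} if $\ell\ge R^{-\eta_1}$. We give labels $\sigma(u)$ to some words, starting with $\sigma(\emptyset)=(0,\emptyset,1/R,t)$.

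Let $u$ have a nonfinal label $\sigma$, and let $a$ be a block. If $|F_\sigma(aw)|>3W$ for all $w$, we discard $ua$. Otherwise we fix $w_*$ with $|F_\sigma(aw_*)|\le3W$, depending only on $\sigma$ and $a$. The word $ua$ then gets the label $\sigma'=(n+1,v',\ell',y')$, where
\begin{itemize}
\item $\ell'$ is the largest element of $e^{\zeta\bZ}$ not exceeding $\ell/\lambda(Y^v,a)$;
\item $v'$ is the shortest ending of $va$ with $KG_{v'}\le\ell'$, and $v'=va$ if there is none;
\item $y'$ is the multiple of $\ell'$ for which $0\le F_{\sigma'}(w_*)-F_\sigma(aw_*)<1$.
\end{itemize}
The point is that $\sigma'$ depends only on $\sigma$ and $a$. So words with the same label have the same labelled continuations.

We have $4\ell\le\ell'\le e^{CL}\ell$, so $n\le\log R$. Write $u=u^-v$. By construction
\begin{equation}\label{e.crit}
G_v\ge e^{-CL}\ell,\qquad\text{and }KG_v\le\ell\text{ if }v\ne u .
\end{equation}
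In the case $v\ne u$, the bound $\ell\le C_LR^{-\eta_1}$ gives $|v|\ge C^{-1}\eta_1\log R$. We choose $\eta_2$ so small that this implies $\vartheta^{|v|}\le\zeta$. We will take $c+\eta_3<\eta_2/2$.

\begin{lemma}\label{lLab}
Let $R$ be large, and let $u$ have label $\sigma=(n,v,\ell,y)$.
\begin{enumerate}
\item[(a)] We have $\ell/\ell_u=1+O(\zeta\log R)$. If $\sigma$ is final, then $r_u\le CR^{\eta_1-1}$ and $|u|\ge C^{-1}\log R$. There are at most $R^{C\eta_1}$ final labels.
\item[(b)] We have $|F_u(w)-F_\sigma(w)|\le2n$ whenever one of the two values has modulus at most $8W$.
\item[(c)] There is $J$, independent of $L$, such that $v'$ is obtained from $va$ by deleting at most $J$ initial blocks.
\item[(d)] Given $\sigma'$, $a$, and $v$, there are at most ten possibilities for $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (P1), the quantity $\log(\ell/\ell_u)$ changes by $O(\zeta)$ at each step. For a final label, $R^{-\eta_1}\le\ell\le C_LR^{-\eta_1}$, which gives the bounds on $r_u$ and $|u|$. By \eqref{e.crit}, $|v|\le C\eta_1\log R$. There are at most $C_L/\zeta$ values of $\ell$. Since $y$ is bounded, there are at most $C/\ell$ values of $y$.

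(b) If $v'\ne va$, both $Y^{va}$ and $Y^{v'}$ have the form $Z^{v'}$ with $Z\in\cY$. Apply the upper bound in (P2) to the points $w,w_*$. If one of $|F_{\sigma'}(w)|$ and $|F_\sigma(aw)|$ is at most $9W$, we obtain
\begin{equation}\label{e.step}
|F_{\sigma'}(w)-F_\sigma(aw)|\le1+CG_{v'}/\ell'+O(\zeta W)\le2 .
\end{equation}
If $v'=va$, the same holds without the middle term. Now (b) follows by induction, as $2n\le W$.

(c) If $i\ge1$ blocks are deleted, then $G_{va}\le C\vartheta^{Li}G_{v'}\le\vartheta^{Li}e^{CL}\ell$. But $G_{va}\ge e^{-CL}\ell$ by \eqref{e.crit}. This bounds $i$.

(d) The number $\log\ell\in\zeta\bZ$ is confined to an interval of length $\zeta$. Given $\ell$, apply \eqref{e.step} at a point where $|F_{\sigma'}|\le4W$. This confines the integer $y/\ell$ to an interval of length $4$. (The label with $n=0$ is unique.)
\end{proof}

The \emph{extended label} $\sigma^+(u)$ consists of $\sigma(u)$ and the last $J$ blocks of $u^-$, or all of $u^-$ if it is shorter. Clearly $\sigma^+(ua)$ is determined by $\sigma^+(u)$ and $a$. Moreover, there is $J'=J'(L)$ such that
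\begin{equation}\label{e.forget}
\sigma^+(uz)\text{ is determined by }\sigma(u)\text{ and }z,\text{ if }z\text{ has at least }J'\text{ blocks.}
\end{equation}
If $v=u$, this is trivial. Otherwise $KG_v\le\ell$. Deleting $J$ initial blocks of $v$ multiplies $G$ by at most $C_L$, and appending $J'$ blocks divides it by $4^{J'}$. So after $J'$ steps at least $J$ blocks of $v$ have been deleted.

We define
\[
E=\bigcup_{u\text{ final}}\{uw\colon|F_{\sigma(u)}(w)|\le2W\}.
\]
By Lemma~\ref{lLab}(b), a sequence with $|F_\emptyset|\le W$ is never discarded, and
\begin{equation}\label{e.E}
\{|F_\emptyset|\le W\}\subset E\subset\{|F_\emptyset|\le3W\}.
\end{equation}

\subsection{Words with the same label}

Put $T_\sigma=\{|F_\sigma|\le5W\}$. For each label fix $w_\sigma$ with $|F_\sigma(w_\sigma)|\le3W+1$. By \eqref{e.step}, $zw_{\sigma(uz)}\in T_{\sigma(u)}$ for every labelled word $uz$.

Let $u\ne u'$ have the same label $\sigma$, and let $u\wedge u'$ be their longest common ending. Put
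\[
d(u,u')=KG_{u\wedge u'}/\ell\le1,\qquad\Delta_{u,u'}=\omega(F_u-F_{u'}).
\]
Then $d(ua,u'a)\le d(u,u')/4$. Let $\zeta'=\zeta W\log^2R$.

\begin{lemma}\label{lComp}
Let $R$ be large and $w,w'\in T_\sigma$.
\begin{enumerate}
\item[(a)] $|\Delta_{u,u'}(w)-\Delta_{u,u'}(w')|\le d(u,u')+\zeta'$.
\item[(b)] Given $\eps>0$, there is $c_1=c_1(L,\eps)>0$ with the following property. If
\[
|\Theta_v(Y^{u^-})-\Theta_v(Y^{u'^-})|\ge\eps\quad\text{and}\quad|X_{Y^u}(w)-X_{Y^u}(w')|\ge\eps,
\]
then $|\Delta_{u,u'}(w)-\Delta_{u,u'}(w')|\ge c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $|F_u|$ and $|F_{u'}|$ are at most $6W$ on $T_\sigma$, and $\ell_u/\ell_{u'}=1+O(\zeta\log R)$. So, with $D=Y^u-Y^{u'}$,
\[
\Delta_{u,u'}(w)-\Delta_{u,u'}(w')=\omega\,\frac{D(w)-D(w')}{\ell_u}+O(\zeta W\log R).
\]
Apply (P2), in which $\delta\le12W\ell_u=o(1)$. For (a) use the word $u\wedge u'$. For (b) use the word $v$ and \eqref{e.crit}.
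\end{proof}

\section{Cancellation}\label{sCancel}

\subsection{Majorants}

Fix $\omega$. For a final word put
\[
S(u)=\int_{\{|F_{\sigma(u)}|\le2W\}}e^{i\omega F_u}\,d\nu,\qquad H(u)=\nu\{|F_{\sigma(u)}|\le2W\}.
\]
For the other labelled words we proceed by downward induction on the length. Summing over the labelled words $ua$, put
\[
S(u)=\sum_ap_aS(ua),\qquad H^+(u)=\sum_ap_aH(ua).
\]
Call $u$ \emph{resonant} if $|S(u)|>e^{-c}H^+(u)$. Call $u$ \emph{damped} if no word with the same extended label is resonant. Put $H(u)=e^{-c}H^+(u)$ if $u$ is damped, and $H(u)=H^+(u)$ otherwise.

By induction, $|S|\le H$ and $H(u)$ depends only on $\sigma^+(u)$. The integral in Proposition~\ref{pMain} has modulus $|S(\emptyset)|$, so it remains to bound $H(\emptyset)$. From now on we ignore the words with $H=0$.

\begin{lemma}\label{lCone}
If $u\ne u'$ have the same label $\sigma$, then
\[
\big|S(u)-e^{i\Delta_{u,u'}(w_\sigma)}S(u')\big|\le(2d(u,u')+o(1))H(u').
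\]
\end{lemma}

\begin{proof}
Denote the left side by $b(u,u')$. We use Lemma~\ref{lComp}(a). If $\sigma$ is final, then $b(u,u')\le(d(u,u')+\zeta')H(u')$. Otherwise, since $\Delta_{ua,u'a}(w)=\Delta_{u,u'}(aw)$,
\[
b(u,u')\le\sum_ap_a\,b(ua,u'a)+(d(u,u')+\zeta')e^cH(u').
\]
The sum of $p_zH(u'z)$ over the words $z$ with $j$ blocks is at most $e^{cj}H(u')$. Iterating, we get
\[
b(u,u')\le\sum_{0\le j\le\log R}\big(4^{-j}d(u,u')+\zeta'\big)e^{c(j+1)}H(u').
\]
This suffices, since $c$ is small and $c+\eta_3<\eta_2/2$.
\end{proof}

\subsection{Resonant words have few pasts}

Let $\eps\le1/(JL)$ be given by (P3) for $n=JL$, and let $C_0$ be the constant there. Put $\eps_0=8^{-1/q}$. For nonfinal $u$, consider the probability vector
\[
P_u(a)=p_aH(ua)/H^+(u).
\]
Call $u$ \emph{narrow} if some set $B(u)$ of at most $C_0e^{h_0L}$ blocks has $P_u(B(u))\ge1-\eps_0$. Call a label \emph{late} if it leads to a final label in at most $n_*$ steps. Since $\ell$ grows geometrically, the number of prefixes of a word with late labels is bounded independently of $R$.

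\begin{lemma}\label{lKey}
One can choose $n_*$, and then any small $c$, so that the following holds for large $R$. Let $\sigma$ be a label which is not late and is carried by some word $u_*$ which is not narrow, with $|u_*^-|\ge1/\eps$. Then for $j\le J$, as $u$ ranges over the resonant words with label $\sigma$, the last $j$ blocks of $u^-$ take at most $C_0e^{h_0Lj}$ values.
\end{lemma}

\begin{proof}
By (P3a), it suffices to derive a contradiction from two resonant words $u,u'$ with label $\sigma$ and $|\Theta_v(Y^{u^-})-\Theta_v(Y^{u'^-})|\ge\eps$.

Take $n_*\ge J'$, and let $z$ range over the labelled continuations with $n_*$ blocks. By \eqref{e.forget}, $H(uz)=H(u'z)=H(u_*z)$. Let $\pi(z)$ be the probability vector proportional to $p_zH(uz)$. Put
\[
\psi(z)=\frac{S(uz)}{H(uz)},\qquad\psi'(z)=\frac{S(u'z)}{H(uz)},\qquad w_z=zw_{\sigma(uz)}\in T_\sigma .
\]
We have $|\psi|\le1$, and resonance gives $|\sum\pi\psi|\ge e^{-c(n_*+1)}$. So $\psi$ is within $\sqrt{2c(n_*+1)}$ of a constant of modulus one in $L^2(\pi)$. The same holds for $\psi'$. By Lemma~\ref{lCone},
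\[
|\psi(z)-e^{i\Delta_{u,u'}(w_z)}\psi'(z)|\le2\cdot4^{-n_*}+o(1).
\]
Hence, in $L^2(\pi)$, the function $z\mapsto e^{i\Delta_{u,u'}(w_z)}$ is within
\begin{equation}\label{e.almost}
2\sqrt{2c(n_*+1)}+2\cdot4^{-n_*}+o(1)
\end{equation}
of a constant.

Now fix $z$. The function $Y^u$ varies by $o(1)$ on $T_\sigma$. By (P3b), the words $\tilde z$ with $|X_{Y^u}(w_z)-X_{Y^u}(w_{\tilde z})|<\eps$ have at most $C_0e^{h_0L}$ first blocks. The law of the first block under $\pi$ is at least $e^{-cn_*}P_{u_*}\ge P_{u_*}/2$. As $u_*$ is not narrow, the remaining words $\tilde z$ have $\pi$-measure at least $\eps_0/2$. For these, Lemma~\ref{lComp} gives
\[
c_1\le|\Delta_{u,u'}(w_z)-\Delta_{u,u'}(w_{\tilde z})|\le3/2 .
\]
So the distance in $L^2(\pi)$ from $e^{i\Delta_{u,u'}(w_z)}$ to the constants is at least $c_1\sqrt{\eps_0}/8$. This contradicts \eqref{e.almost} if $n_*$ is large and $c$ is small.
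\end{proof}

\subsection{Final estimates}

\begin{proof}[Proof of Proposition~\ref{pMain}]
Put $h=h_1-h_0$, and choose $q$ with $3qJ\log\#\cA\le h/4$. Let $u=a_1\dots a_N$ be a final word, with prefixes $u_n=a_1\dots a_n$. Suppose that $k$ of these are damped. The contribution of $u$ to $H(\emptyset)$ is
\[
p_ue^{-ck}H(u)=H(\emptyset)\prod_{n<N}P_{u_n}(a_{n+1}).
\]
Recall that $LN\ge C^{-1}\log R$. We distinguish four classes of final words.

\smallskip
\noindent\emph{Class 1: at least $qN$ prefixes are damped.}
By \eqref{e.E}, these words contribute at most
\[
R^{-cq/(CL)}\,m(3W/R)\le R^{s-1+\eta_3+o(1)-cq/(CL)}.
\]
We choose $\eta_3$ small compared with $cq/(CL)$.

\smallskip
\noindent\emph{Class 2: at least $qN$ prefixes $u_n$ are narrow with $a_{n+1}\notin B(u_n)$.}
These words contribute at most
\[
H(\emptyset)\sum_{N\ge1}2^N\eps_0^{qN}\le H(\emptyset)/3 .
\]

\smallskip
\noindent\emph{Class 3: at least $qN$ prefixes $u_n$ are narrow with $a_{n+1}\in B(u_n)$.}
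Put $\tilde p_a=p_ar_a^{s-1}$. By (P4), the sum of $\tilde p_a$ over $B(u_n)$ is at most $Ce^{-hL}$.

Next we bound the sum over all blocks $a$ which are not discarded after a given label $(n,v,\ell,y)$. The cylinder of such a block lies in $\{|Y^v-y|\le Cr_a\}$. So those with $e^{-j-1}<r_a\le e^{-j}$ have total measure at most $m(Ce^{-j})$. Sum over $j\le CL$ and use the definition of $s$. If $L$ is large, we find that the sum of $\tilde p_a$ is at most $e^{qhL/4}$.

Finally, $p_u\le C^Nr_u^{1-s}\prod_n\tilde p_{a_n}$ by (P1). Summing also over the at most $2^N$ sets of narrow times, we see that the class contributes at most
\[
CR^{s-1+\eta_1}\sum_N\big(2Ce^{qhL/4}(Ce^{-hL})^q\big)^N\le R^{s-1+2\eta_1-qh/C}
\]
for large $L$.

\smallskip
\noindent\emph{Class 4: the remaining words.}
Call a time $n$ \emph{exceptional}, for $0\le n\le N$, if $u_n$ is damped, is narrow, or has a late label. There are at most $3qN+o(\log R)$ exceptional times. We count the words with given $N$ by reconstructing their labels $\sigma_N,\sigma_{N-1},\dots$ backwards. There are at most $R^{C\eta_1}$ choices of $\sigma_N$, and $2^{N+1}$ choices of the set of exceptional times.

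Suppose that $\sigma_n$ is known, and with it $a_n$. To find the ending in $\sigma_{n-1}$ we need the last $j_n$ blocks of $u_n^-$, where $0\le j_n\le J$. There are $J+1$ choices of $j_n$. Then Lemma~\ref{lLab}(d) leaves at most ten choices of $\sigma_{n-1}$.

At an exceptional time we allow all $(\#\cA)^{LJ}$ choices of blocks. At any other time $u_n$ is not damped, so these blocks are those of a resonant word with label $\sigma_n$. Since $u_n$ is not narrow, Lemma~\ref{lKey} leaves at most $C_0e^{h_0Lj_n}$ choices. The lemma does not apply when $|u_n^-|<1/\eps$. But all such steps together concern only the first $1/\eps$ letters of $u$, and they cost a constant factor.

Every block of $u$ is recovered in this way, and $\sum j_n\le N$. So the class contains at most
\[
R^{C\eta_1}C^Ne^{(h_0+h/4)LN}
\]
words with $N$ blocks. By (P4) and Lemma~\ref{lLab}(a), each has $p_u\le Ce^{-h_1LN}R^{\eta_1-1}$. For large $L$ the class thus contributes at most $R^{-1+C\eta_1-h/C}$.

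\smallskip
Choose $\eta_1$ small and add the four bounds. Absorbing Class 2 into the left side gives $H(\emptyset)\le R^{s-1-c_0}$ for some $c_0>0$.
\end{proof}

\section{Continuous densities and recurrence}\label{sDens}

\begin{proof}[Proof of Theorem~\ref{tD}]
Let $\chi$ be a Schwartz function whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\chi_R(y)=R\chi(Ry)$. Then $\chi_R-\chi_{R/2}=R\,k(R\,\cdot)$, where $\hat k$ is supported in $\{1/2\le|\omega|\le2\}$. Thus
\[
(Y_*\nu)*(\chi_R-\chi_{R/2})(t)=R\int k(R(t-Y))\,d\nu .
\]
Off $E$, the argument of $k$ has modulus at least $R^{\eta_3}$, so this part decays faster than any power of $R$. On $E$, we use Fourier inversion and Proposition~\ref{pMain}. For large $R$ and all $Y$ this gives
\begin{equation}\label{e.LP}
\|(Y_*\nu)*(\chi_R-\chi_{R/2})\|_\infty\le CR^{s-c_0}.
\end{equation}
Summing over dyadic scales, $\|(Y_*\nu)*\chi_R\|_\infty\le R^{\max(s-c_0,0)+o(1)}$ for $R=2^j$.

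Test against a nonnegative Schwartz function which is at least $1$ on $[t-1/R,t+1/R]$ and has frequencies in $[-R,R]$. We get $R\,m(1/R)\le R^{\max(s-c_0,0)+o(1)}$. So $s\le\max(s-c_0,0)$, that is, $s=0$. Now \eqref{e.LP} is the Littlewood--Paley criterion for a uniformly H\"older density.
\end{proof}

\begin{lemma}\label{lRec}
There are $\kappa>0$ and a finite set $\mathcal W$ of nonempty words with the following properties. Every $\rho_Y$ exceeds $\kappa$ somewhere. If $\rho_Y(t)\ge\kappa$, then $\rho_{Y^u}(t_u)\ge2\kappa$ for some $u\in\mathcal W$.
\end{lemma}

\begin{proof}
The first claim holds for small $\kappa$, since the supports are uniformly bounded. For small $\delta$, let $\mathcal W$ be the set of words $u$ with $r_u\le\delta$ which have no proper prefix with this property. Their cylinders partition $\Sigma$, and $r_u\asymp\delta$. By continuity, for every $t$,
\[
\rho_Y(t)=\sum_{u\in\mathcal W}\frac{p_u}{\lambda(Y,u)}\,\rho_{Y^u}(t_u).
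\]
The cylinders of the nonzero terms lie in $\{|Y-t|\le C\delta\}$. Hence
\[
\rho_Y(t)\le C_1(\rho_Y(t)+\delta^\gamma)\max_{u\in\mathcal W}\rho_{Y^u}(t_u),
\]
with $C_1$ independent of $\delta$. Take $\kappa\le1/(4C_1)$ and $\delta^\gamma\le\kappa$.
\end{proof}

\section{Markov structures and proof of the main theorems}\label{sProof}

\subsection{Full branches}\label{ssBranch}

Let $\varphi$ be $\varphi^\cu$ or $\varphi^\s$, and let $0<\eps_1<(P(\varphi)-\htan)/2$. We recall the classical construction of a horseshoe carrying almost all of the pressure; see \cite[Supplement]{KH} and \cite{ACW}. For endomorphisms it is done in the inverse limit.

Take a separated set of long orbit segments which nearly realizes $P(\varphi)$. Take a much smaller box $B$, centred at a point of $\Lambda$, with axes along the invariant directions there. By transitivity and shadowing, we can extend the segments by a bounded amount so that they start and end very near the centre. Keep those with the same extension lengths and the same effect on the orientation of $E^\cu$, respectively $E^\s$. This loses only a bounded factor. Passing to concatenations, we may assume that this orientation is preserved and that the common length $n_0$ is a multiple of any given integer.

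The graph transform now yields disjoint compact sets $H_a\subset B$, $a\in\cA$, which cross $B$ in the stable direction. Their images under $f_a=f^{n_0}|_{H_a}$ cross $B$ in the unstable directions. The orbits stay near $\Lambda$, and orbits from different $H_a$ are separated. Narrow cones around the axes are invariant, with rates as strong as we wish.

Let $\varrho_a$ be the infimum of the central contraction along the branch $a$. This means the contraction of $f_a^{-1}$ in the direction $E^\cu$, respectively of $f_a$ in the direction $E^\s$. Then $\sum_a\varrho_a\ge e^{(P(\varphi)-\eps_1)n_0}$. We put
\[
p_a=\frac{\varrho_a}{\sum_b\varrho_b},\qquad h_1=(P(\varphi)-\eps_1)n_0,\qquad h_0=(\htan+\eps_1)n_0 .
\]
In both cases below $r_u\ge C^{-1}\prod_i\varrho_{u_i}$, so (P4) holds.

\subsection{Proof of Theorem~\ref{tA}}

\subsubsection*{The planar quotient}
We first extend $E^\s$ to a $C^{1+\alpha}$ line field which is invariant near $\Lambda$ under an iterate $f^{n}$. Start from a smooth approximation of $E^\s$, and compose pullback by $f^n$ with a cutoff equal to one near $\Lambda$. By the Pinching hypothesis, the $C^r$ section theorem \cite{HPS} gives a $C^{1+\alpha}$ fixed point for some $\alpha>0$.

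Choose $B=Q\times[-4,4]$, with $Q=[-4,4]^2$, in a flow box of this line field. Let the coordinates $(x,y)$ on $Q$ correspond to $E^\uu$ and $E^\cu$. The inverse branches induce $C^{1+\alpha}$ embeddings $g_a\colon Q\to(-1,1)^2$ with disjoint images and $\|Dg_a\|\le1/2$. For $z\in Q$ and $|\theta|\le1/4$,
\[
g_a^*(dy-\theta\,dx)=m_a(z,\theta)\,\big(dy-\Gamma_a(z,\theta)\,dx\big),
\]
where $m_a>0$, $|\Gamma_a|\le1/5$, and $0<|\partial_\theta\Gamma_a|\le1/2$. Put $g_u=g_{u_1}\circ\dots\circ g_{u_n}$ and $z(w)=\lim_ng_{w_1\dots w_n}(0)$.

Let $\cY$ consist of the $C^1$ functions $Y$ on $Q$ with $Y(0)=0$, $\partial_yY>0$, and $\partial_yY(0)=1$ which satisfy two further conditions. The slope $\theta_Y=-\partial_xY/\partial_yY$ of the level curves is at most $1/5$ in modulus. The $\alpha$-H\"older constants of $\theta_Y$ and $\log\partial_yY$ are at most $A$ and $A^2$, respectively. Put
\[
Y(w)=Y(z(w)),\qquad\lambda(Y,a)=\partial_y(Y\circ g_a)(0),\qquad Y^a=\frac{Y\circ g_a-Y(g_a(0))}{\lambda(Y,a)}.
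\]
The chain rule gives
\[
\theta_{Y^a}(z)=\Gamma_a\big(z,\theta_Y(g_az)\big),\qquad\partial_y(Y\circ g_a)(z)=m_a\big(z,\theta_Y(g_az)\big)\,\partial_yY(g_az).
\]
So $Y^a\in\cY$ if $A$ is large.

\subsubsection*{Properties {\rm(P1)--(P3)}}
Let $r_v$ and $G_v$ be the products of $m_a$ and of $|\partial_\theta\Gamma_a|$ along $v$, evaluated for the function $y$ at $z=0$. By bounded distortion,
\begin{equation}\label{e.dist}
\theta_{Y^v}-\theta_{Z^v}=\mathcal G\cdot(\theta_Y-\theta_Z)\circ g_v,\qquad|\partial_yY^v-\partial_yZ^v|\le C\vartheta^{|v|},
\end{equation}
where $\mathcal G$ has constant sign and $|\mathcal G|\asymp G_v$. For the second estimate, split the product of the $m_a$ in the middle. In the outer half the points are exponentially close, and in the inner half the slopes are. This gives (P1).

Put $\Theta_v(Y)=\theta_Y(g_v(0))$, and let $X_Y(w)$ be the abscissa of $z(w)$. Join $z(w)$ to $z(w')$ by an arc of a level curve of $Y^v$, followed by a vertical segment of length at most $C\delta$. On the segment, $D$ changes by at most $C\vartheta^{|v|}\delta$. On the arc,
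\[
\frac{dD}{dx}=-\partial_yZ^v\cdot(\theta_{Y^v}-\theta_{Z^v})=-\partial_yZ^v\cdot\mathcal G\cdot\big(\Theta_v(Y)-\Theta_v(Z)+O(\vartheta^{|v|})\big).
\]
This gives (P2).

In (P3b) the points $z(w)$ lie in a set of diameter at most $C\eps$, so there is only one beginning.

For (P3a), let $u$ tend to a left-infinite sequence $j$. Then $\theta_{Y^u}(z(w))$ converges, uniformly in $Y$ and $w$, to the projected slope of $E^\uu$ at the point of $\Lambda$ with past $j$ and future $w$. Points with the same future and the same projected slope are tangent. Indeed, their projected slopes agree at all later return times, and the derivative of the projection along the foliation is Lipschitz on leaves. So such points have at most $Ce^{h_0i}$ endings of length $i$. If (P3a) failed for some $n$ and every $\eps$, passing to limits would contradict this bound.

\subsubsection*{The open set of arcs}
Let $\kappa$ and $\mathcal W$ be as in Lemma~\ref{lRec}, and let $\eps>0$ be small. Let $\cD$ be the set of $C^1$ arcs
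\[
x\mapsto(x,\gamma_1(x),\gamma_2(x))\in B,\qquad|x|\le3,
\]
with $|\gamma_2|,|\gamma_2'|<1$, for which some $Y\in\cY$ satisfies
\[
|\gamma_1'(x)-\theta_Y(x,\gamma_1(x))|<\eps\ \text{ for all }x,\qquad\rho_Y\big(Y(0,\gamma_1(0))\big)>\kappa .
\]
This set is $C^1$-open. It is nonempty, as it contains level curves.

Take an arc in $\cD$, put $t=Y(0,\gamma_1(0))$, and let $u\in\mathcal W$ be given by Lemma~\ref{lRec}. Along the arc, $Y=t+O(\eps)$. Since $\rho_{Y^u}(t_u)>0$, the level curve $\{Y^u=t_u\}$ meets $[-1,1]^2$. So the image of a subarc under the branch $u$ is a graph over $[-4,4]$, on which $Y^u=t_u+O(\eps)$.

The slope of this image differs from $\theta_{Y^u}$ by at most $\eps/2$, because $|\partial_\theta\Gamma_a|\le1/2$. Its stable coordinate and stable slope are less than $1/2$, by the cone conditions. If $\eps$ is small, Theorem~\ref{tD} shows that $\rho_{Y^u}>3\kappa/2$ at its centre.

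Thus the image belongs to $\cD$ with uniform margins. The set $\mathcal W$ is finite and the functions $\theta_Y$ are equicontinuous. So for all $g$ in a $C^1$-neighbourhood of $f$, every arc in $\cD$ has a subarc which an iterate of $g$ maps onto an arc in $\cD$ without leaving $U$. The resulting nested subarcs contain a point of $\bigcap_{n\ge0}g^{-n}(U)$. \qed

\subsection{Proof of Theorem~\ref{tB}}

\subsubsection*{The family of projections}
Let $B=[-4,4]^2$, with $x$ unstable and $y$ stable. We may assume that $H_a\subset\{|x|<1\}$. Each $w\in\Sigma$ determines an unstable curve $\gamma_w$ by $\gamma_{aw}=f_a(\gamma_w\cap H_a)$. These curves are uniformly $C^{1+\alpha}$ graphs over $[-4,4]$, of slope at most $1/10$.

An element $Y\in\cY$ is a pair. Its first member is a curve $\{x=c(y)\}$ with $|c|\le3$ and $|c'|\le1/10$. Its second member is an increasing coordinate $h(y)$ on this curve, with $h(0)=0$ and $h'(0)=1$. We bound the H\"older constants of $c'$ and $\log h'$ by $A$ and $A^2$, with $A$ large.

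Let $y_w$ be the height at which $\gamma_w$ crosses the curve, and put $Y(w)=h(y_w)$. The element $Y^a$ is the preimage of the curve under $f_a$, with the coordinate $h\circ f_a$ normalized.

\subsubsection*{Properties {\rm(P1)--(P3)}}
Let $r_v$ be the stable contraction along $v$, and $G_v$ the inverse of the unstable expansion. Let $(c,h)$ and $(\tilde c,\tilde h)$ be the pairs of $Y^v$ and $Z^v$. The usual distortion estimates give (P1) and
\[
|c-\tilde c|\le CG_v,\qquad|c'-\tilde c'|+|h'-\tilde h'|\le C\vartheta^{|v|}.
\]
For a pair $Y$ with curve $c$, put $X_Y(w)=m/(1-mc'(y_w))$, where $m$ is the slope of $\gamma_w$ at the crossing. Fix $w_0\in\Sigma$, and let $\Theta_v(Y)$ be the abscissa at which $\gamma_{vw_0}$ crosses the curve of $Y$.

Taylor's formula gives, after increasing $\vartheta$,
\[
D(w)=(h-\tilde h)(y_w)-h'(y_w)\,X_{Y^v}(w)\,(\tilde c-c)(y_w)+O(\vartheta^{|v|}G_v).
\]
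The arc of $\gamma_w$ between the two curves is mapped, with expansion $\asymp1/G_v$, onto the arc of $\gamma_{vw}$ between the curves of $Y$ and $Z$. Since $\gamma_{vw}$ is exponentially close to $\gamma_{vw_0}$,
\[
|(\tilde c-c)(y_w)|\ge G_v\big(C^{-1}|\Theta_v(Y)-\Theta_v(Z)|-C\vartheta^{|v|}\big).
\]
As $|y_w-y_{w'}|\le C\delta$, subtracting the formulas for $w$ and $w'$ gives (P2).

In (P3a) there is only one ending. Indeed, the curves of the $Y^u$ with different endings of length $i$ lie in disjoint compact sets.

For (P3b), let $|u|\to\infty$ and $\eps\to0$, and pass to limits. The curves of $Y^u$ converge to a stable manifold. We obtain unstable curves through one point of $\Lambda$ with one common direction. Different beginnings of length $i$ give different preimages of this point at time $-n_0i$. So there are at most $t_{n_0i}\le Ce^{h_0i}$ of them.

\subsubsection*{The open set}
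Let $\mathcal O$ be the set of points $(c(y),y)$ such that $\rho_Y(h(y))\ge\kappa$ for some $Y=(c,h)\in\cY$. It is nonempty. By Lemma~\ref{lRec}, every point of $\mathcal O$ has a preimage, along a word $u\in\mathcal W$, at which the density for $Y^u$ is at least $2\kappa$.

The curve of $Y^u$ lies in $\{|x|<1\}$, so its small horizontal translates also define elements of $\cY$. By Theorem~\ref{tD} and \eqref{e.cont}, $\mathcal O$ contains a ball of uniform radius around this preimage. In particular $\mathcal O$ has nonempty interior.

For $g$ close to $f$, the finitely many inverse branches concerned move points by less than this radius. So every point of $\mathcal O$ has a $g$-preimage in $\mathcal O$ along an orbit in $U$. Iterating gives a backward orbit in $U$. \qed

\begin{thebibliography}{DGGJ}

\bibitem[ARW]{ARW} A.~Algom, F.~Rodriguez Hertz, and Z.~Wang, \emph{Smooth projections of self-similar measures}, arXiv:2607.15635.

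\bibitem[ACW]{ACW} A.~Avila, S.~Crovisier, and A.~Wilkinson, \emph{$C^1$ density of stable ergodicity}, arXiv:1709.04983.

\bibitem[AGT]{AGT} A.~Avila, S.~Gou\"ezel, and M.~Tsujii, \emph{Smoothness of solenoidal attractors}, Discrete Contin. Dyn. Syst. \textbf{15} (2006).

\bibitem[BKK]{BKK} B.~B\'ar\'any, A.~K\"aenm\"aki, and I.~Kolossv\'ary, \emph{Projections of self-affine sets onto lines}, arXiv:2607.14740.

\bibitem[Bi]{Bie} S.~Biebler, \emph{Almost blenders and parablenders}, arXiv:2012.15528.

\bibitem[BD]{BD} C.~Bonatti and L.~J.~D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

\bibitem[BDV]{BDV} C.~Bonatti, L.~J.~D\'iaz, and M.~Viana, \emph{Discontinuity of the Hausdorff dimension of hyperbolic sets}, C. R. Acad. Sci. Paris \textbf{320} (1995).

\bibitem[CKOZ]{CKOZ} M.~Capi\'nski, B.~Krauskopf, H.~Osinga, and P.~Zgliczy\'nski, \emph{Characterising blenders via covering relations and cone conditions}, arXiv preprint (2022).

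\bibitem[DN]{DN} R.~Devaney and Z.~Nitecki, \emph{Shift automorphisms in the H\'enon mapping}, Comm. Math. Phys. \textbf{67} (1979).

\bibitem[DGGJ]{DGGJ} L.~J.~D\'iaz, K.~Gelfert, M.~Gr\"oger, and T.~J\"ager, \emph{Hyperbolic graphs: critical regularity and box dimension}, arXiv:1702.06416.

\bibitem[DP]{DP} L.~J.~D\'iaz and S.~A.~P\'erez, \emph{Blender-horseshoes in center-unstable H\'enon-like families}, arXiv:1804.02577.

\bibitem[Do]{Dol} D.~Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998).

\bibitem[DJ]{DJ} S.~Dyatlov and L.~Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE \textbf{11} (2018).

\bibitem[HMT]{HMT} A.~Hammerlindl, N.~McAlister, and W.~Tucker, \emph{An algorithm to detect and rigorously verify blenders}, arXiv:2603.21603.

\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh, and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

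\bibitem[HKOS]{HKOS} S.~Hittmeyer, B.~Krauskopf, H.~Osinga, and K.~Shinohara, \emph{Existence of blenders in a H\'enon-like family: geometric insights from invariant manifold computations}, Nonlinearity \textbf{31} (2018).

\bibitem[KH]{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, with a supplement by A.~Katok and L.~Mendoza, Cambridge University Press, 1995.

\bibitem[LPTX]{LPTX} J.~Li, W.~Pan, Y.~Tong, and D.~Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem[MS]{MS} C.~G.~Moreira and W.~L.~Silva, \emph{On the geometry of horseshoes in higher dimensions}, arXiv:1210.2623.

\bibitem[MY]{MY} C.~G.~Moreira and J.-C.~Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. \textbf{154} (2001).

\bibitem[Ts]{Tsu} M.~Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity \textbf{14} (2001).

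\bibitem[Wu]{Wu} M.~Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.

\end{thebibliography}

\end{document}
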